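\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\oo}{\otimes}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cU}{{\cal U}}
\newcommand{\id}{{\rm id}}
\newcommand{\ad}{{\rm ad}\,}
\newcommand{\tr}{{\rm tr}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\prop}[1]{\medskip\underline{Proposition #1.}}
\newcommand{\pf}{\medskip\underline{Proof.} }
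\newtheorem{theor}{Theorem}

\begin{document}

\begin{center}
{\Large\bf Explicit twists for arbitrary classical $r$-matrices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Constant solutions of the classical Yang-Baxter equation in finite
dimensional complex Lie algebras are quantized explicitly, with no
restriction on the algebra or on the symmetric part. Every solution is split
into a Belavin-Drinfeld part and a part whose twist is written through the
Campbell-Hausdorff series. In any finite dimensional representation this
leads to an $R$-matrix whose entries are polynomials in $\hbar$ and in
exponentials $e^{\mu\hbar}$. It follows that every matrix solution of the
classical equation is the linear term of a solution of the quantum equation
which is polynomial in $\hbar$. The construction is extended to all finite
dimensional complex Lie bialgebras. Drinfeld associators are not used.
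\end{abstract}

\section{Introduction}

Each representation of a quasitriangular Hopf algebra \cite{DR} gives a
solution of the quantum Yang-Baxter equation
\begin{equation}\label{QYB}
R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}.
\end{equation}
If $R=1+\hbar r+\ldots$, then $r$ satisfies the classical equation
\begin{equation}\label{CYB}
[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0 .
\end{equation}
To recover $R$ from $r$ is one of the original problems of quantum group
theory. Etingof and Kazhdan \cite{EK} proved that this is always possible in
formal power series. Their series is built from a Drinfeld associator and
gives no closed expression. The later general formula of Merkulov and
Willwacher \cite{MW} involves transcendental integrals.

Closed expressions have been found one family at a time. For a simple Lie
algebra and nonzero invariant $r+r_{21}$ the solutions were listed by Belavin
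and Drinfeld \cite{BD}, and the corresponding twists of the Drinfeld-Jimbo
algebra \cite{DR,JIM} were written by Etingof, Schedler and Schiffmann
\cite{ESS}. For skew $r$ there is Drinfeld's power series \cite{D83}, and a
collection of finite formulas which began with the jordanian twist
\cite{GGS,OG}. Kulish, Lyakhovsky and Mudrov \cite{KLM} extended that twist to
$sl(N)$. They also showed that for a class of semidirect sums such twists come
from group cocycles, the deformed coproduct being given by the
Campbell-Hausdorff series. Further skew families were treated in
\cite{KLO,LS,EH}. Etingof and Gelaki \cite{EG} noticed that the formal series
terminates in algebraic representations if $r\in\fg\wedge\fn$, where $\fn$ is
the Lie algebra of the unipotent radical.

Here all solutions are treated at once. Let $V$ be a finite dimensional space
and let $r\in{\rm End}(V)^{\oo2}$ be any solution of (\ref{CYB}). We show that
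$$
r=r_\fs+\nu+f+\kappa ,
$$
where $r_\fs$ is of Belavin-Drinfeld type, $\nu$ is a solution raising a
certain grading of $V\oo V$, and $f$ and $\kappa$ are diagonal. We then prove
that
\begin{equation}\label{main}
R(\hbar)=e^{\hbar\kappa}\,J_{21}^{-1}\,\cR_\fs B_\nu\,J,\qquad
J=J_T\,J_\nu\,e^{\hbar f/2},
\end{equation}
is a quantization of $r$. In this formula $\cR_\fs$ is a Drinfeld-Jimbo
$R$-matrix and $J_T$ is the twist of \cite{ESS}. The new factors $J_\nu$ and
$B_\nu$ are computed from the Campbell-Hausdorff series and are polynomial in
$\hbar$. The entries of (\ref{main}) are finite sums of terms
$c\,\hbar^ke^{\mu\hbar}$, so $R(\hbar)$ solves (\ref{QYB}) for every complex
$\hbar$. As a consequence, {\em every matrix solution of {\rm(\ref{CYB})} has a
polynomial quantization}
$$
R=1+\hbar r+\hbar^2r_2+\ldots+\hbar^Nr_N
$$
(Theorem 2). The same method gives a universal $R$-matrix for each finite
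dimensional quasitriangular Lie bialgebra (Theorem 1), and a quantization
without associators of each finite dimensional Lie bialgebra (Theorem 3). To
our knowledge such results were previously available only for special classes
like those listed above.

Several known ideas enter the proof. The passage from two coalgebras to a
twist is that of \cite{EK}, see also \cite{SEV}. Manin triples in reductive Lie
algebras were classified by Delorme \cite{DEL}. Automorphisms which straighten
the Campbell-Hausdorff series go back to Kashiwara and Vergne \cite{KV}, and
their relation to the pentagon equation was found by Alekseev and Torossian
\cite{AT}, see also \cite{AET}. That the Kashiwara-Vergne problem itself
becomes elementary for quadratic Lie algebras was shown in \cite{AT2}. What
makes these tools sufficient is a pair of facts proved below. The simple ideals
of a classical double are coupled to the rest of it only through a Cartan
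subalgebra. On the rest, the elementary solutions of the pentagon equation can
be realized inside the enveloping algebra.

Section 2 recalls how twists are obtained from coalgebras. The splitting of a
classical double is established in Sec.3, and the Campbell-Hausdorff twists are
constructed in Sec.4. The $R$-matrices are assembled in Sec.5. In Sec.6 the
construction is extended to Lie bialgebras which need not be quasitriangular.

\section{Twists and coalgebras}

Lie algebras are complex and, except for free ones and their automorphism
algebras in Sec.4, finite dimensional. Modules over ${\mathbb C}[[\hbar]]$ are
topologically free and tensor products are completed. The {\em legs} of a
tensor in $\fg\oo\fg$ are the vectors obtained by applying a linear functional
to either factor.

A Lie algebra $\fd$ is quadratic if it carries a nondegenerate invariant
symmetric form. The inverse tensor is denoted by $t$. A subalgebra $\fa$ is
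Lagrangian if $\fa^\perp=\fa$. A Lie bialgebra $\fa_+$ is the same as a Manin
triple, that is, a decomposition $\fd=\fa_+\oplus\fa_-$ into Lagrangian
subalgebras. The canonical element $r=\sum e_i\oo e^i\in\fa_+\oo\fa_-$ of the
double $\fd$ satisfies (\ref{CYB}) and $r+r_{21}=t$.

A pair $(\fg,\rho)$ is quasitriangular if $\rho\in\fg\oo\fg$ satisfies
(\ref{CYB}) and $\rho+\rho_{21}$ is invariant. The legs of any solution of
(\ref{CYB}) span a subalgebra on which it is quasitriangular \cite{RSTS,EK}.
The double $\fd(\fg)=\fg\oplus\fg^*$ of such a pair has two homomorphisms
$\pi_\pm$ onto $\fg$, identical on $\fg$, with
\begin{equation}\label{pi}
\pi_+(\xi)=(\xi\oo\id)\rho,\qquad\pi_-(\xi)=-(\id\oo\xi)\rho,\qquad
\xi\in\fg^* .
\end{equation}
Their kernels are orthogonal to each other. They send $t$ to
$\pm(\rho+\rho_{21})$, and $\pi_+$ sends $r$ to $\rho$. Thus every solution of
(\ref{CYB}) is the image of the canonical element of a double.

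A quasitriangular quasi-bialgebra $(\cA,\Delta,\Phi,B)$ \cite{DQH} has a
braided category of modules. The associativity map is $\Phi$, and the braiding
$\beta$ is $B$ followed by the flip. The main axioms are
\begin{equation}\label{pent}
\begin{array}{c}
\Phi^{1,2,34}\Phi^{12,3,4}=\Phi^{2,3,4}\Phi^{1,23,4}\Phi^{1,2,3},\\[4pt]
B^{12,3}=\Phi^{3,1,2}B^{1,3}(\Phi^{1,3,2})^{-1}B^{2,3}\Phi^{1,2,3},\\[4pt]
B^{1,23}=(\Phi^{2,3,1})^{-1}B^{1,3}\Phi^{2,1,3}B^{1,2}(\Phi^{1,2,3})^{-1},
\end{array}
\end{equation}
where $B^{12,3}=(\Delta\oo\id)B$ and so on. By a twist we mean an invertible
element $J\in\cA\oo\cA$, sent to $1$ by the counit in either factor, such that
\begin{equation}\label{TE}
\Phi\,J^{12,3}J^{1,2}=J^{1,23}J^{2,3}.
\end{equation}
Then $J^{-1}\Delta J$ is coassociative and $J_{21}^{-1}BJ$ is a universal
$R$-matrix for it. When $\Phi=1$, the twisting element in the convention of
\cite{KLM} is $J^{-1}$. Twists can be performed in succession, and
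$e^{\hbar y}$ is a twist of a Hopf algebra whenever the legs of $y$ are
commuting primitive elements \cite{RES}.

The next statement is the scheme of \cite{EK}. We include the argument because
it will be applied to other data than in that paper.

\prop{1} Let $\fd=\fa_+\oplus\fa_-$ be a Manin triple. Let
$(\cA,\Delta,\Phi,B)$ be a deformation of $(\cU(\fd),\Delta,1,1)$ with
$B_{21}B=1+\hbar t+\ldots$. Let $M_\pm$ be counital coalgebras in the category
of $\cA$-modules, whose coproducts $i_\pm$ satisfy $\beta i_\pm=i_\pm$, and
which reduce modulo $\hbar$ to $\cU(\fd)/\cU(\fd)\fa_\pm$. Choose lifts $1_\pm$
of the unit classes with counit $1$. Then the map
$\phi\colon\cA\to M_+\oo M_-$, $\phi(a)=a(1_+\oo1_-)$, is bijective. Let $\Psi$
be the product of associativity maps and of $B$ which, followed by the flip
$P_{23}$, braids the two middle factors. Then
\begin{equation}\label{EKJ}
J=(\phi^{-1}\oo\phi^{-1})\,P_{23}\,\Psi\,\bigl(i_+(1_+)\oo i_-(1_-)\bigr)
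\end{equation}
is a twist, $J_{21}^{-1}BJ=1+\hbar r+\ldots$, and the twisted algebra has a
Hopf subalgebra quantizing $\fa_+$.

\pf Modulo $\hbar$ the map $\phi$ is bijective by the Poincar\'e-Birkhoff-Witt
(PBW) theorem. The tensor product of two coalgebras in a braided category is a
coalgebra, and coassociativity of $M_+\oo M_-$ is the equation (\ref{TE}).

We now omit the associativity maps. Call a morphism $M_+\oo X\to Y$ an arrow
from $X$ to $Y$. Ordinary morphisms become arrows by means of the counit. Put
$$
f\circ g=f(\id\oo g)(i_+\oo\id),\qquad
f\boxtimes g=(f\oo g)(\id\oo\beta\oo\id)(i_+\oo\id\oo\id).
$$
The identity $\beta i_+=i_+$ gives
$(f\boxtimes g)\circ(f'\boxtimes g')=(f\circ f')\boxtimes(g\circ g')$. By means
of $\phi$, vectors of a module $V$ are identified with arrows from $M_-$ to
$V$, and $J(v\oo w)=(v\boxtimes w)\circ i_-$.

Arrows $x$ from $M_-$ to itself act on all modules by composition, and so form
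a subalgebra $\cA_+\subset\cA$. Modulo $\hbar$ the arrow $y1_-$,
$y\in\cU(\fa_+)$, acts as $y$. Hence $\cA_+$ is a flat deformation of
$\cU(\fa_+)$. Since $J$ is invertible, we can write
$i_-\circ x=\sum(x'\boxtimes x'')\circ i_-$. The twisted coproduct of $x$ is
then $\sum x'\oo x''$, so $\cA_+$ is a sub-bialgebra. Antipodes exist because
they exist modulo $\hbar$.

Naturality of $\beta$ and the identities $\beta i_\pm=i_\pm$ give
$\beta J(1_+\oo w)=J(w\oo1_+)$ and $\beta J(v\oo1_-)=J(1_-\oo v)$. So
$J_{21}^{-1}BJ$ fixes all vectors $1_+\oo w$ and $v\oo1_-$. Its linear term
lies in $\fd\oo\fd$, as for any universal $R$-matrix, and therefore in
$\fa_+\oo\fa_-$. The sum of this term and its flip is $t$, so the term equals
$r$. $\bullet$

\section{Splitting of classical doubles}

Let $\fd$ be quadratic and let $\fs$ be the sum of its simple ideals. Then
$$
\fd=\fs\oplus\fe,\qquad t=t_\fs+t_\fe ,
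$$
where $\fe$ is the centralizer of $\fs$. The sum is orthogonal because
$\fs=[\fs,\fs]$, and $\fe$ has no simple ideals.

The algebra $\fe$ has an ideal $\fj$ such that (cf. \cite{KO})
\begin{equation}\label{flag}
\fj\subset\fj^\perp,\qquad[\fj^\perp,\fj^\perp]\subset\fj,\qquad
[\fj,\fj^\perp]=0 .
\end{equation}
To see this, let $\fr$ be the radical of $\fe$. The module
$\fr^\perp\cong(\fe/\fr)^*$ is completely reducible. A complement to
$\fr\cap\fr^\perp$ in it is a semisimple ideal, hence zero. So $\fr^\perp$ is
isotropic, and we take a maximal isotropic ideal $\fj$ containing it. By
maximality every submodule of $\fj^\perp/\fj$ is nondegenerate, so
$\fj^\perp/\fj$ is a direct sum of irreducible submodules. These are solvable
ideals, since $\fj^\perp\subset\fr$, and irreducibility makes them abelian. The
last relation in (\ref{flag}) holds for any ideal by invariance of the form.

\prop{2} If $\fa\subset\fs\oplus\fe$ is a Lagrangian subalgebra and $\fc$ is its
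projection to $\fs$, then $[\fc,\fc]\subset\fa$.

\pf We use induction on $\dim\fs$. Suppose that $\fc$ lies in a proper
parabolic subalgebra $\fp=\fn\oplus\fk\oplus\fz$, where $\fn$ is the
nilradical, $\fk$ is semisimple and $\fz$ is the centre of the Levi factor.
Then $\fa\supset(\fp\oplus\fe)^\perp=\fn$. So $\fa=\fn\oplus\fa'$, with $\fa'$
Lagrangian in $\fk\oplus(\fz\oplus\fe)$. If $\fc'$ is the projection of $\fa'$
to $\fk$, then $[\fc,\fc]\subset\fn+[\fc',\fc']\subset\fa$ by induction.

Suppose that $\fc$ lies in no proper parabolic subalgebra. Then its algebraic
hull has no unipotent radical \cite{BT} and no central torus, so $\fc$ is
semisimple. Let $\fc_1$ be the projection of $\fa$ to $\fe$, and take
orthogonal complements in $\fe$. We have $\fa\cap\fe=\fc_1^\perp$, and the two
projections identify $\fc/(\fa\cap\fs)$ with $\fc_1/\fc_1^\perp$. This algebra
is semisimple, so the solvable ideal $\fj^\perp\cap\fc_1$ of $\fc_1$ lies in
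$\fc_1^\perp$. Passing to complements we get $\fc_1\subset\fj+\fc_1^\perp$,
whence $\fc_1=(\fj\cap\fc_1)+\fc_1^\perp=\fc_1^\perp$. Therefore
$\fc\subset\fa$. $\bullet$

\prop{3} Let $\fd=\fs\oplus\fe$ be a double with canonical element $r$, and let
$r_\fs$ be the component of $r$ in $\fs\oo\fs$. There is an abelian subalgebra
$\fl\subset\fs$ leaving $r_\fs$ invariant such that
\begin{equation}\label{split}
r=r_\fs+\rho,\qquad\rho\in(\fl\oplus\fe)^{\oo2},\qquad\rho+\rho_{21}=t_\fe .
\end{equation}
Both $r_\fs$ and $\rho$ satisfy (\ref{CYB}).

\pf Let $\fc_\pm$ be the projections of $\fa_\pm$ to $\fs$, and put
$\fl=\fc_+\cap\fc_-$. By Proposition 2, $[\fl,\fl]\subset\fa_+\cap\fa_-=0$ and
$[\fl,\fa_\pm]\subset\fa_\pm$. So $\fl$ leaves $r$, and with it $r_\fs$,
invariant. Since $t$ has no mixed component, the mixed part of $r$ is
$m-m_{21}$ with $m\in\fs\oo\fe$. The inclusion $r\in\fa_+\oo\fa_-$ gives
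$m\in\fc_+\oo\fe$ and $m_{21}\in\fe\oo\fc_-$. Hence $m\in\fl\oo\fe$, which is
(\ref{split}).

The tensor $r_\fs$ is a homomorphic image of $r$. The terms of (\ref{CYB})
which contain both $r_\fs$ and $\rho$ are
$$
[(r_\fs)_{12},\rho_{13}+\rho_{23}]+[\rho_{12}+\rho_{13},(r_\fs)_{23}]
+[\rho_{12}+\rho_{32}-(t_\fe)_{23},(r_\fs)_{13}] .
$$
They vanish by invariance of $r_\fs$, so $\rho$ is a solution too. $\bullet$

\section{Campbell-Hausdorff twists}

We begin with a solution of (\ref{pent}) in a group of substitutions, following
\cite{AT,AET}. Let $G_n$ be the set of $n$-tuples $g=(g_1,\ldots,g_n)$ of
exponentials of Lie series in free variables $x=(x_1,\ldots,x_n)$. The rules
$$
(g\cdot x)_i=g_i(x)\,x_i\,g_i(x)^{-1},\qquad(gh)_i(x)=g_i(h\cdot x)\,h_i(x)
$$
make it a prounipotent group. Its Lie algebra consists of $n$-tuples of Lie
series with the bracket
\begin{equation}\label{br}
[\![u,v]\!]=[u,v]+du([v,x])-dv([u,x]),
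\end{equation}
where commutators of tuples are taken componentwise. Let $S_n\subset G_n$ be
the subgroup preserving $x_1+\ldots+x_n$. Upper indices denote homomorphisms
between these groups, for example
$$
g^{12,3}=(g_1,g_1,g_2)(x_1+x_2,x_3),\qquad g^{1,3}=(g_1,1,g_2)(x_1,x_3).
$$
Elements placed on disjoint sets of indices commute. An element of $S_k$
commutes with any element in which its indices are merged into one group, as
$g^{1,2}$ does with $h^{12,3}$. This follows from the equivariance of Lie series
under simultaneous conjugation.

Put $\cD(x_1,x_2)=\ln(e^{x_1}e^{x_2})$. Collecting the terms of Dynkin's formula
according to their first letter, write
$$
x_1+x_2-\cD(x_2,x_1)=[x_1,Q_1]+[x_2,Q_2],\qquad
Q_1=\tfrac14x_2+\ldots,\quad Q_2=-\tfrac14x_1+\ldots,
$$
and set
$$
A=(A_1,A_2)=\Bigl(\frac{\ad x_1}{1-e^{-\ad x_1}}\,Q_1,\
\frac{\ad x_2}{e^{\ad x_2}-1}\,Q_2\Bigr).
$$
Let $F=F(1)\in G_2$ be the ordered exponential defined by
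\begin{equation}\label{F}
\frac{dF(s)}{ds}\,F(s)^{-1}=s^{-1}A(sx),\qquad F(0)=1 .
\end{equation}
Differentiating $e^{x_1}e^{x_2}$, one sees that the derivative of $\cD$ along
the vector field $[A,x]$ equals $-\frac d{ds}\,s^{-1}\cD(sx)$ at $s=1$
\cite{KV}. Hence $s^{-1}\cD(s\,F(s)\cdot x)$ does not depend on $s$, and
\begin{equation}\label{FD}
\cD(F\cdot x)=x_1+x_2 .
\end{equation}
For a bracketed word $p=(p'p'')$ define $F_p=F_{p'}F_{p''}F^{p',p''}$, with
$F_p=1$ for a single letter. For instance $F_{(12)3}=F^{1,2}F^{12,3}$. With
$b=(1,e^{x_1})\in G_2$ put
\begin{equation}\label{PhiB}
\Phi=F_{1(23)}^{-1}F_{(12)3},\qquad B=(F^{2,1})^{-1}\,b\,F,\qquad
\Psi=F_{(13)(24)}^{-1}\,b^{2,3}\,F_{(12)(34)} .
\end{equation}
By (\ref{FD}) and the associativity of $\cD$, these elements belong to $S_3$,
$S_2$ and $S_4$.

They satisfy (\ref{pent}). Indeed, by the commutation rules above each factor
$\Phi$ in (\ref{pent}) equals $F_q^{-1}F_p$, where $p$ and $q$ are the
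bracketings it connects. Each factor $B^{i,k}$ equals $F_q^{-1}b^{i,k}F_p$ in
the same way. The pentagon therefore telescopes, and the hexagons reduce to
$$
F^{1,2}b^{12,3}=b^{1,3}b^{2,3}F^{1,2},\qquad
F^{2,3}b^{1,23}=b^{1,3}b^{1,2}F^{2,3}.
$$
The first relation is (\ref{FD}) and the second is equivariance. The same
cancellation shows that $\Psi$ is the product which braids the middle factors.
The linear part of $\ln\Phi$ is zero, and that of $\ln B$ is
$\frac12(x_2,x_1)$. Putting a variable equal to zero and deleting its component
turns $F$, $\Phi$ and $B$ into $1$.

From now until Proposition 5 inclusive, $\fd$ is a quadratic Lie algebra without
simple ideals, and $\fj$ is an ideal as in (\ref{flag}). We identify $S(\fd^n)$
with polynomials on $\fd^n$, and write $\sym$ for the symmetrization map
$S(\fd^n)\to\cU(\fd)^{\oo n}$. Let $u$ be an element of degree $k$ in the Lie
algebra of $S_n$, so that $\sum[u_i,x_i]=0$. By Drinfeld's lemma
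\cite[\S6]{DGT}, $u$ is the gradient of the invariant polynomial
$f_u=\frac1{k+1}\sum(x_i,u_i(x))$. Put
\begin{equation}\label{hat}
\hat u=\hbar^k\,\sym(f_u).
\end{equation}

\prop{4} The map $u\mapsto\hat u$ is a Lie algebra homomorphism. It integrates
to a homomorphism $g\mapsto\hat g$ from $S_n$ to the invariant elements of
$\cU(\fd)^{\oo n}[[\hbar]]$, and $(\cU(\fd)[[\hbar]],\Delta,\hat\Phi,\hat B)$ is
a quasitriangular quasi-bialgebra with $\hat B=1+\hbar t/2+\ldots$.

\pf Say that elements of $\fj$, $\fj^\perp$ and $\fd$ have {\em order} at most
$0$, $1$ and $2$ respectively, and extend this filtration multiplicatively to
$S(\fd^n)$. By (\ref{flag}) each bracket lowers the order by two, and an
element of negative order is zero. The tensor $t$ has order at most $2$. The
polynomial $f_u$ is obtained from $k$ copies of $t$ by $k-1$ brackets, so its
order is at most $2$ as well.

The product in an enveloping algebra has the form
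$$
\sym(f)\,\sym(f')=\sum_m\sym\,C_m(f,f'),
$$
where $C_m$ contains $m$ brackets, $C_0=ff'$, $C_1=\frac12\{f,f'\}$ and
$C_m(f',f)=(-1)^mC_m(f,f')$. If $f$ and $f'$ have order at most $2$, then
$C_m=0$ for $m\ge3$. Hence
$$
[\sym(f),\sym(f')]=\sym\{f,f'\}.
$$
Now $\{f_u,f_v\}=\sum(x_i,[u_i,v_i])$. Since $du$ and $dv$ are symmetric, the
gradient of this function is (\ref{br}). So $\{f_u,f_v\}=f_{[\![u,v]\!]}$.

Symmetrization commutes with coproducts, counits and permutations of factors.
Therefore (\ref{pent}) and the counit axioms pass from $\Phi,B$ to
$\hat\Phi,\hat B$. Finally, $u=(x_2,x_1)$ gives $\hat u=\hbar t$. $\bullet$

\medskip
Let $\fa\subset\fd$ be a Lagrangian subalgebra and $M=\cU(\fd)/\cU(\fd)\fa$. The
element $\hat\Phi$ need not fix $1\oo1\oo1$, so the coproduct of $M$ has to be
corrected. For $g\in G_n$ define a formal function on $\fa^n$ by
\begin{equation}\label{jac}
j_\fa(g)(x)=\det\nolimits_{\fa^n}\Bigl(\frac{\partial(g\cdot x)}{\partial x}
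\Bigr)\prod_i\det\nolimits_\fa\bigl({\rm Ad}\,g_i(x)\bigr)^{-1}.
\end{equation}
It is a cocycle: $j_\fa(gh)(x)=j_\fa(g)(h\cdot x)\,j_\fa(h)(x)$. Its derivative
at the identity in the direction $u$ is $-{\rm div}\,u$, where
$$
{\rm div}\,u=\tr_{\fa^n}\bigl(y\mapsto du([x,y])\bigr).
$$
This formula shows that $j_\fa$ is compatible with upper indices, for example
$j_\fa(g^{12,3})=j_\fa(g)(x_1+x_2,x_3)$. It also shows that $\ln j_\fa(g)$ is a
series of traces, taken in $\fa$, of words in the operators $\ad x_i$.

Such traces are $\fa$-invariant. They are constant along
$(\fa\cap\fj^\perp)^n$, because $\fj^\perp$ acts by zero on $\fd/\fj^\perp$,
$\fj^\perp/\fj$ and $\fj$. Any formal function $p$ on $\fa^n$ which is constant
in these directions is the restriction of a series $\tilde p$ in $S(\fj^n)$. We
associate with it the vector
$$
|p\rangle=\tilde p(\hbar x)\,1^{\oo n}\in M^{\oo n}[[\hbar]].
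$$
The choice of $\tilde p$ does not matter, since $\fj$ is abelian and
$\fj\cap\fa$ kills $1$.

\prop{5} The module map $i\colon M[[\hbar]]\to M^{\oo2}[[\hbar]]$ with
$i(1)=|j_\fa(F)^{1/2}\rangle$ is counital and coassociative with respect to
$\hat\Phi$, and satisfies $\beta i=i$. Consequently, for a Manin triple without
simple ideals the conclusions of Proposition 1 hold with
\begin{equation}\label{CH}
J=(\phi^{-1}\oo\phi^{-1})\,P_{23}\,\hat\Psi\,
\Bigl(|j_{\fa_+}(F)^{1/2}\rangle\oo|j_{\fa_-}(F)^{1/2}\rangle\Bigr).
\end{equation}

\pf The vector $i(1)$ is $\fa$-invariant, so $i$ is well defined. We claim that
\begin{equation}\label{act}
\hat g^{-1}|p\rangle=|\,p(g\cdot x)\,j_\fa(g)^{1/2}\rangle,\qquad g\in S_n .
\end{equation}
Take a basis of $\fd$ containing bases of $\fa$, $\fj$ and $\fj^\perp$, and let
$y_\alpha$ be the resulting basis of $\fa^n$. The polynomial $f_u$ vanishes on
$\fa^n$, so $f_u=\sum f_\alpha y_\alpha$, where each term has order at most $2$.
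On $\fa^n$ the functions $f_\alpha$ are the coordinates of the gradient $u$. The
terms $C_m(f_\alpha,y_\alpha)$ with $m\ge2$ have negative order, and $y_\alpha$
kills $1^{\oo n}$. Hence
$$
\sym(f_u)\,1^{\oo n}=\tfrac12\sum\{y_\alpha,f_\alpha\}\,1^{\oo n}.
$$
The sum on the right has order $0$, that is, it lies in $S(\fj^n)$. Since
$\{y,f\}=df([x,y])$, its restriction to $\fa^n$ is ${\rm div}\,u$. Moreover
$[\sym(f_u),\tilde p]=\{f_u,\tilde p\}=-d\tilde p([u,x])$. Thus
$$
\hat u\,|p\rangle=|-dp([u,x])+\tfrac12\,p\,{\rm div}\,u\rangle ,
$$
which integrates to (\ref{act}).

The cocycle identity and the invariance of $j_\fa(F)$ give
$$
(i\oo\id)\,i(1)=|j_\fa(F_{(12)3})^{1/2}\rangle,\qquad
(\id\oo i)\,i(1)=|j_\fa(F_{1(23)})^{1/2}\rangle .
$$
By (\ref{act}) and the equality $F_{1(23)}\Phi=F_{(12)3}$, the element
$\hat\Phi^{-1}$ takes the second vector to the first. Similarly $F^{2,1}B=bF$
and $j_\fa(b)=1$, so $\hat B^{-1}$ takes $i(1)_{21}$ to $i(1)$. The counit axiom
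holds because $j_\fa(F)=1$ when $x_1=0$ or $x_2=0$. $\bullet$

\medskip
\underline{Note}. No equation has to be solved in order to evaluate (\ref{CH}).
It consists of the rational Lie series (\ref{F}), two determinants, and the
undeformed PBW reordering $\phi^{-1}$.

\medskip
Call a quasitriangular pair $(\fg,\rho)$ {\em radical} if $\rho+\rho_{21}$ has
zero image in every simple quotient of $\fg$. All skew solutions are of this
kind. The double of a radical pair has no simple ideals. Indeed, a simple ideal
cannot lie in the isotropic ideal $\ker\pi_+\cap\ker\pi_-$. So one of the maps
(\ref{pi}) would identify it with a direct summand of $\fg$, and the component
of $\rho+\rho_{21}$ in this summand would be nonzero.

For a radical pair we denote by $\Phi_\rho$, $B_\rho$, $J_\rho$ the images under
$\pi_+$ of $\hat\Phi$, $\hat B$ and (\ref{CH}). They satisfy (\ref{pent}) and
(\ref{TE}), and
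$$
(J_\rho)_{21}^{-1}B_\rho J_\rho=1+\hbar\rho+\ldots
$$
The elements $\Phi_\rho$ and $B_\rho$ are formed from the legs of
$\rho+\rho_{21}$ alone. If $y\in\fg$ leaves $\rho$ invariant, then it leaves
$J_\rho$ invariant, because $\ad y$ preserves the subalgebras $\fg$, $\fg^*$ and
the ideal $\fj$ of the double.

The following estimate will make the series terminate.

\prop{6} Let $(\fg,\nu)$ be quasitriangular. Suppose that the Lie algebra $\fg$
has a finite decreasing filtration by integer degrees in which $\nu$ has degree
at least $1$. Then the pair is radical, and the coefficients of $\hbar^n$ in
$B_\nu^{\pm1}$ and $J_\nu^{\pm1}$ have degree at least $n$.

\pf The tensor $\nu+\nu_{21}$ acts nilpotently on $\fg\oo\fg$. The Casimir
tensor of a simple Lie algebra is not nilpotent on the square of its adjoint
module, so the pair is radical.

Take a basis $e_i$ of $\fg$ adapted to the filtration, with degrees $p_i$, and
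give $e^i\in\fg^*$ the degree $1-p_i$. The cobracket raises the degree, so
$\fd=\fd(\fg)$ becomes a filtered Lie algebra. The map $\pi_+$ respects the
filtrations and $t$ has degree $1$. By (\ref{hat}) the estimate holds for
$\hat B$ and $\hat\Psi$. The map $\phi$ respects the filtrations, and so does
$\phi^{-1}$, by a comparison of PBW bases.

It remains to consider the two determinants. Let $\fa=\fa_\pm$ and
$$
\theta(y_1,\ldots,y_n)=\tr_\fa(\ad y_1\cdots\ad y_n),\qquad y_k\in\fa .
$$
Suppose that there are elements $y_k'\in y_k+\fj^\perp$ whose degrees have
positive sum. Then $\ad y_1'\cdots\ad y_n'$ is nilpotent. It coincides with
$\ad y_1\cdots\ad y_n$ on $\fd/\fj^\perp$, $\fj^\perp/\fj$ and $\fj$, so the
latter operator is nilpotent too and $\theta(y_1,\ldots,y_n)=0$. Compose
$\theta$ with a filtered projection of $\fd/\fj^\perp$ onto the image of $\fa$.
We get a multilinear form on $\fd/\fj^\perp$ which vanishes on tensors of
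positive degree, that is, an element of $\fj^{\oo n}$ of degree at least $n$.
This proves the estimate for $|j_\fa(F)^{1/2}\rangle$. The estimate is preserved
by products and inverses. $\bullet$

\section{Universal and polynomial $R$-matrices}

We first quantize the term $r_\fs$ of (\ref{split}) by means of known results.
Write $t_\fs=\sum\lambda_kt_k$, where $t_k$ is inverse to the Killing form of
the $k$-th simple factor and $\lambda_k\in{\mathbb C}^*$. For a chosen Borel
subalgebra, let $\cU_\hbar(\fs,t_\fs)$ be the tensor product of the
Drinfeld-Jimbo algebras of the factors, with parameters $\lambda_k\hbar$.

The equation (\ref{CYB}) for the skew part of $r_\fs$ contains only the squares
$\lambda_k^2$. Choose signs so that all the numbers $\lambda_k'=\pm\lambda_k$
lie in one half-plane, as in \cite{DEL}, and put $t'=\sum\lambda_k't_k$. Then
$r'=r_\fs+(t'-t_\fs)/2$ is a solution with $r'+r'_{21}=t'$. The Belavin-Drinfeld
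classification \cite{BD} applies to it. (For semisimple $\fs$ and such $t'$ this
is \cite[Th\'eor\`eme 5]{DEL} for the double $\fs\oplus\fs$.) So, for a suitable
triangular decomposition $\fs=\fn_-\oplus\fh\oplus\fn_+$,
\begin{equation}\label{BD}
r'=\tfrac12\,t'_\fh-\sigma+\sum_{\alpha>0}e_\alpha\oo f_\alpha
+\sum_{\alpha>0}\sum_{k\ge1}T^k(e_\alpha)\wedge f_\alpha .
\end{equation}
Here $(e_\alpha,f_\alpha)=1$, and $T$ is a nilpotent isometry between two sets
of simple roots, extended to an endomorphism of $\fn_+$. The tensor
$\sigma\in\Lambda^2\fh$ satisfies
$((\alpha-T\alpha)\oo\id)\sigma=\frac12((\alpha+T\alpha)\oo\id)t'_\fh$ whenever
$T\alpha$ is defined.

Let $\fh_T\subset\fh$ be the common kernel of the forms $\alpha-T\alpha$. Then
$\fl\subset\fh_T$. Indeed, regarded as an operator on $\fs$, the tensor $r'$
preserves $\fh$, is unipotent on $\fn_+$ and is nilpotent on $\fn_-$. So
$\fn_+$ and $\fn_-$ are the sets of ad-nilpotent elements in two of its
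generalized eigenspaces. An element leaving $r'$ invariant therefore normalizes
$\fn_\pm$ and lies in $\fh$, and the last sum in (\ref{BD}) forces it into
$\fh_T$.

Let $\cR'$ be the universal $R$-matrix of $\cU_\hbar(\fs,t')$. By
\cite[Sec.6]{ESS}, $T$ extends to the quantum Borel subalgebra and there is a
twist
\begin{equation}\label{JT}
J_T=(T\oo\id)(\cR')\,(T^2\oo\id)(\cR')\cdots(T^n\oo\id)(\cR')\,e^{\hbar y}.
\end{equation}
Here $T^{n+1}\fn_+=0$, and $y\in\fh\oo\fh$ is given there explicitly in terms of
$T$ and $\sigma$. This twist is $\fh_T$-invariant and turns $\cR'$ into a
quantization of $r'$.

In \cite{ESS} the form is positive on real roots, and our case reduces to that
one. The isometry $T$ links only factors whose $\lambda'_k$ have the same
argument, and on each such group of factors one rescales $\hbar$. The part of
$\sigma$ which mixes different groups lies in $\Lambda^2\fh_T$, and contributes
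an abelian twist which is absorbed in $y$.

Finally, on each factor with $\lambda_k'=-\lambda_k$ replace $\cR'$ by
$(\cR'_{21})^{-1}$. This gives another universal $R$-matrix $\cR_\fs$ of the
same Hopf algebra, and
$$
(J_T)_{21}^{-1}\cR_\fs J_T=1+\hbar r_\fs+\ldots
$$

The other term of (\ref{split}) is covered by Sec.4. The pair
$(\fl\oplus\fe,\rho)$ is radical, since
$t_\fe\in\fj^\perp\oo\fe+\fe\oo\fj^\perp$ and $\fj^\perp$ is solvable.

\begin{theor}
For any double $\fd=\fs\oplus\fe$ the element $J=J_TJ_\rho$ is a twist of the
quasi-bialgebra $\cU_\hbar(\fs,t')\oo\cU(\fe)[[\hbar]]$ with associativity
element $\Phi_\rho$. The twisted Hopf algebra has the universal $R$-matrix
$$
J_{21}^{-1}\,\cR_\fs B_\rho\,J=1+\hbar r+\ldots
$$
Every quasitriangular pair is quantized by an image of such a Hopf algebra.
\end{theor}

\underline{Proof.} The elements $\Phi_\rho$ and $B_\rho$ involve only $\fe$, so
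$\cR_\fs B_\rho$ makes the tensor product quasitriangular. The twist $J_T$
commutes with $\Phi_\rho$ and with the coproducts of $\fl\oplus\fe$. Hence
(\ref{TE}) for $J$ is the product of the equations (\ref{TE}) for $J_T$ and for
$J_\rho$. The linear terms add up to $r_\fs+\rho$.

For $\fd=\fd(\fg)$ we have $\fg=\pi_+(\fs)\oplus\pi_+(\fe)$. We apply $\pi_+$ to
$\cU(\fe)$, and the counit to the Drinfeld-Jimbo algebras of those simple
factors which $\pi_+$ kills. $\bullet$

\medskip
The series $J_\rho$ need not terminate in a representation. To obtain a finite
formula we first remove a diagonal part from $\rho$, by a procedure of
Poincar\'e-Dulac type. (Toral and unipotent parts of twists for solvable
algebraic groups are studied in \cite{GEL}.)

Let $V$ be a finite dimensional $\fd$-module. Write
$V=\bigoplus L_i\oo W_i$, where the $L_i$ are irreducible $\fs$-modules and the
$W_i$ are indecomposable $\fe$-modules. The Lie algebra
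$$
\fm=\fl\oplus\bigoplus_i gl(W_i)
$$
acts on $V$, and we regard $\rho$ as an element of $\fm\oo\fm$. When bases of
the $W_i$ are chosen, $\ft\subset\fm$ denotes the sum of $\fl$ and the diagonal
matrices.

\prop{7} The spaces $W_i$ have graded bases in which $\rho=\kappa+f+\nu$, with
the following properties. The tensor $\kappa$ is symmetric and its legs are
combinations of the identity operators $1_i\in gl(W_i)$. The tensor $f$ belongs
to $\Lambda^2\ft$. The tensor $\nu$ satisfies (\ref{CYB}), is invariant under
the legs of $f$, and has only components of positive degree ($\fl$ having
degree $0$).

\pf Let $X$ and $Y$ be composition factors of $W_i$ and $W_k$. The solvable
ideal $\fj^\perp$ acts on them by scalars, so $t_\fe$ acts on $X\oo Y$ as
$a\oo1+1\oo a'$. By invariance and Schur's lemma this operator is a scalar. The
scalar is the eigenvalue on $X$ of the central element
$(\id\oo\tr_Y)t_\fe/\dim Y$ of $\fe$. A central element has only one eigenvalue
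on the indecomposable module $W_i$. So the scalar does not depend on $X$, nor,
by symmetry, on $Y$. Denote it by $2\kappa_{ik}$ and put
$\kappa=\sum\kappa_{ik}1_i\oo1_k$. The legs of $\kappa$ are central, so
$\rho-\kappa$ satisfies (\ref{CYB}).

In bases adapted to composition series the legs of $\rho-\kappa$ are block
triangular. The block diagonal part of $\rho-\kappa$ is again a solution, and it
is skew by the choice of $\kappa$. If the subalgebra spanned by its legs acts
reducibly on some block, we refine the blocks and take the block diagonal part
again. The process ends with a skew solution $f$ whose legs span a subalgebra
acting irreducibly on all blocks. This subalgebra is reductive. A reductive Lie
algebra spanned by the legs of a skew solution is abelian (Drinfeld; see
\cite[Sec.6]{EG}). So the blocks are one dimensional and $f\in\Lambda^2\ft$.

Numbering the blocks at each step defines a grading. Every matrix component of
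$\nu=\rho-\kappa-f$ has a lexicographically positive sequence of degrees. A
combination of these gradings with rapidly decreasing positive integer
coefficients therefore gives all components of $\nu$ positive degree.

Decompose $\nu=\sum\nu_\gamma$ by weights $\gamma$ of $\ft$ in $\fm\oo\fm$. The
weight determines the degree. Put $v_\gamma=(\gamma\oo\id)f$, and call $\gamma$
resonant if $v_\gamma=0$. Suppose that all components of degree less than $n$
are resonant. Let $\gamma$ be a nonresonant weight of degree $n$, and
$v=v_\gamma$. Sums of resonant weights are resonant, so the terms of
(\ref{CYB}) quadratic in $\nu$ do not contribute to the weight $\gamma$. The
terms linear in $\nu$ give
\begin{equation}\label{lin}
-(\nu_\gamma)_{12}\,v_3+(\nu_\gamma)_{13}\,v_2-v_1\,(\nu_\gamma)_{23}=0 .
\end{equation}
Apply to the third factor a functional $\chi$ which vanishes on off-diagonal
matrices and has $\chi(v)=1$. We obtain
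$$
\nu_\gamma=e\oo v-v\oo e=-[e\oo1+1\oo e,f],\qquad e=(\id\oo\chi)\nu_\gamma .
$$
The element $e$ has degree $n$. Conjugation by $\exp e$ removes $\nu_\gamma$,
and otherwise changes only the terms of degree greater than $n$.

After finitely many such changes of bases all weights of $\nu$ are resonant.
This means that the legs of $f$ leave $\nu$ invariant. The left side of
(\ref{lin}) then vanishes for all weights of $\nu$, so $\nu$ itself satisfies
(\ref{CYB}). $\bullet$

\begin{theor}
Let $V$ be a finite dimensional complex vector space, and let
$r\in{\rm End}(V)^{\oo2}$ satisfy {\rm(\ref{CYB})}. Then {\rm(\ref{main})} is a
solution of {\rm(\ref{QYB})} of the form $1+\hbar r+\ldots$. The entries of
$R(\hbar)$ and of its inverse are finite sums of terms $c\,\hbar^ke^{\mu\hbar}$
with $c,\mu\in{\mathbb C}$ and $k\ge0$. There is also a solution of
{\rm(\ref{QYB})} of the form $1+\hbar r+\ldots$ which is a polynomial in
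$\hbar$.
\end{theor}

\underline{Proof.} By Sec.2, $r$ is the image of the canonical element of a
double acting on $V$. Propositions 3 and 7 give $r=r_\fs+\nu+f+\kappa$. Let
$\fg_1$ be the stabilizer in $\bigoplus gl(W_i)$ of
$\nu+\nu_{21}=t_\fe-2\kappa$, and let $\fg=\fl\oplus\fg_1$. This algebra
contains the legs of $\rho$, $\kappa$ and $f$, hence those of $\nu$. With the
filtration induced from $\fm$, the pair $(\fg,\nu)$ satisfies the conditions of
Proposition 6.

As in Theorem 1, $J_TJ_\nu$ is a twist of
$\cU_\hbar(\fs,t')\oo\cU(\fg_1)[[\hbar]]$. The legs of $f$ leave both $J_T$ and
$J_\nu$ invariant, so they remain primitive, and $e^{\hbar f/2}$ is a further
twist. The legs of $\kappa$ are central and primitive, so a universal $R$-matrix
may be multiplied by $e^{\hbar\kappa}$. Thus (\ref{main}) is a universal
$R$-matrix with linear term $r_\fs+\nu+f+\kappa$.

Let it act on the square of $V[[\hbar]]$. For this we deform each $L_i$ to the
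corresponding $\cU_\hbar(\fs,t')$-module, and choose a weight basis of its
Lusztig lattice. The element $\cR'$ is the product of $e^{\hbar t'_\fh/2}$ and a
quasi-$R$-matrix. The latter acts unipotently, and its components lie in the
integral form generated by divided powers \cite[24.1.6]{LUS}. The map $T$ sends
divided powers of generators to divided powers or to zero. Hence the entries of
$\cR_\fs^{\pm1}$ and $J_T^{\pm1}$ are linear combinations of exponentials.
Degrees in ${\rm End}(V\oo V)$ are bounded, so $J_\nu^{\pm1}$ and $B_\nu^{\pm1}$
are polynomials in $\hbar$ by Proposition 6. The remaining factors of
(\ref{main}) are diagonal exponentials. This proves the statements about
$R(\hbar)$.

Let $\mu_1,\ldots,\mu_m$ be a basis of the free abelian group generated by the
exponents which occur. Then
$R(\hbar)=P(\hbar,e^{\mu_1\hbar},\ldots,e^{\mu_m\hbar})$, where
$P(z,q_1,\ldots,q_m)$ is polynomial in $z$ and $q_i^{\pm1}$. The functions
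$\hbar,e^{\mu_1\hbar},\ldots,e^{\mu_m\hbar}$ are algebraically independent, so
$P$ satisfies (\ref{QYB}) identically. This equation is not affected by scalar
factors. Therefore
$$
\prod_i(1-\mu_i^2\hbar^2)^N\;P(\hbar,\,1+\mu_1\hbar,\ldots,1+\mu_m\hbar)
$$
is a solution. It is a polynomial for large $N$, and it agrees with $R(\hbar)$
modulo $\hbar^2$. $\bullet$

\section{Arbitrary Lie bialgebras}

Theorem 1 quantizes the double of any Lie bialgebra $\fa_+$, but it does not
exhibit a subalgebra quantizing $\fa_+$ itself. To obtain one we construct the
coalgebras of Proposition 1 for a general double $\fd=\fs\oplus\fe$.

By Proposition 2, $\fa_\pm$ remain subalgebras if the bracket of $\fe$ is
replaced by zero. This gives a Manin triple in a reductive Lie algebra, and
\cite[Th\'eor\`eme 5]{DEL} describes it as follows. There are opposite Borel
subalgebras $\fb_\pm\subset\fs$, with one system of Chevalley generators
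$X_\alpha,Y_\alpha,H_\alpha$, such that
\begin{equation}\label{del}
\fa_\pm=\fn(\fp_\pm)\oplus\{x+\theta_\pm x:\ x\in\fk'_\pm\}\oplus\fa'_\pm .
\end{equation}
Here $\fp_\pm\supset\fb_\pm$ is a parabolic subalgebra with nilradical
$\fn(\fp_\pm)$ and Levi factor $\fk'_\pm\oplus\fk''_\pm\oplus\fz_\pm$, whose
centre is $\fz_\pm$. The isomorphism $\theta_\pm\colon\fk'_\pm\to\fk''_\pm$
changes the sign of the form, and sends each triple
$(X_\alpha,Y_\alpha,H_\alpha)$ to a triple $(Y_{\alpha'},X_{\alpha'},-H_{\alpha'})$.
The subspace $\fa'_\pm$ is Lagrangian in $\fz_\pm\oplus\fe$. It equals
$\fa_\pm\cap(\fz_\pm\oplus\fe)$, so it is a subalgebra for the true bracket as
well.

Form $\cU_\hbar(\fs,t_\fs)$ with respect to $\fb_+$, and let $\cR$ be its
standard $R$-matrix. Put
$$
\cA=\cU_\hbar(\fs,t_\fs)\oo\cU(\fe)[[\hbar]],
$$
with associativity element $\hat\Phi$ and braiding element $\cR\hat B$, where
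the hats refer to $\fe$. The two coalgebras are built in the same way, so we
omit the signs $\pm$. Each summand of (\ref{del}) contributes one step.

Let $K=\cU_\hbar(\fk')$, with $R$-matrix $\cR^K$. The parameters of $\fk'$ and
$\fk''$ are opposite. Written on the symmetric Drinfeld-Jimbo generators, the
formula for $\theta$ therefore defines a Hopf algebra isomorphism
$K\to\cU_\hbar(\fk'')$, under which the $R$-matrix of $\cU_\hbar(\fk'')$
corresponds to $(\cR^K_{21})^{-1}$. So the semisimple part of the quantum Levi
algebra is $K\oo K$, with $R$-matrix $\cR^K_{13}(\cR^K_{42})^{-1}$. Put
$$
N=(K\oo K)\oo_{\Delta(K)}{\mathbb C}[[\hbar]],\qquad
i_N(1)=\cR^K_{23}(1\oo1).
$$
The module $N$ is free of rank one over the first factor. The element
$\cR^K_{23}$ is the factorizable twist of $K\oo K$ \cite{RSTS}, and it
intertwines the two orders of the iterated coproduct. Hence $i_N$ is well
defined, counital and coassociative. Both $\cR^K_{13}\cR^K_{23}$ and
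$\cR^K_{42}\cR^K_{41}$ fix $1\oo1$, since they act on the first copy of $N$
through $\Delta(K)$. It follows that
$$
\cR^K_{13}(\cR^K_{42})^{-1}\cR^K_{23}(1\oo1)=\cR^K_{41}(1\oo1),
$$
which is the identity $\beta i_N=i_N$.

Next let $M'$ be the coalgebra of Proposition 5 for $\fa'\subset\fz\oplus\fe$.
On the abelian summand $\fz$ only the linear parts of $\ln\Phi$ and $\ln B$
survive. So the associativity element for $\fz\oplus\fe$ is that of $\fe$, and
the braiding element is $e^{\hbar t_\fz/2}\hat B$. Thus $N\oo M'$ is a coalgebra
with $\beta i=i$ over the product of the quantum Levi algebra and
$\cU(\fe)[[\hbar]]$.

Finally let the quantum parabolic subalgebra $\cU_\hbar(\fp)$ act on $N\oo M'$
through its Hopf projection onto the Levi algebra, and put
\begin{equation}\label{ind}
M=\cU_\hbar(\fs,t_\fs)\oo_{\cU_\hbar(\fp)}(N\oo M').
\end{equation}
The coproduct of $N\oo M'$ extends uniquely to an $\cA$-module map
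$M\to M\oo M$.

\begin{theor}
For every finite dimensional complex Lie bialgebra $\fa_+$ the modules
{\rm(\ref{ind})} satisfy the conditions of Proposition~{\rm1}. Hence
{\rm(\ref{EKJ})} gives a quantization of $\fa_+$ in terms of Drinfeld-Jimbo
algebras and the Campbell-Hausdorff series alone.
\end{theor}

\underline{Proof.} By the quantum PBW theorem $M$ is topologically free, and by
(\ref{del}) it reduces modulo $\hbar$ to $\cU(\fd)/\cU(\fd)\fa$. The coalgebra
axioms are equalities between module maps, so it is enough to check them on the
generating subspace $N\oo M'$. Coassociativity and the counit axiom hold there
by construction. Consider a component of $\cR$ of weight $(\gamma,-\gamma)$,
with $\gamma$ outside the root lattice of the Levi factor. One of its two legs
lies in $\cU_\hbar(\fp)$ and kills $N\oo M'$. So $\cR$ acts on
$(N\oo M')^{\oo2}$ as the $R$-matrix of the Levi algebra, and the identity
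$\beta i=i$ is inherited. $\bullet$

\section{Conclusion}

A constant classical $r$-matrix has been shown to consist of a Belavin-Drinfeld
part, a part of positive degree and a diagonal part. These are quantized by the
twist of \cite{ESS}, by the Campbell-Hausdorff twist (\ref{CH}) and by ordinary
exponentials. The extended jordanian $r$-matrices of \cite{KLM} are examples of
the second kind. The resulting $R$-matrix (\ref{main}) is an elementary function
of $\hbar$, and it can be replaced by a polynomial. The same ingredients
quantize every finite dimensional complex Lie bialgebra.

Some questions are not settled here. The formula for $J_\nu$ is finite in each
representation, but it is less compact than the known products of exponentials,
and we have not determined the least degree of a polynomial quantization. In
Theorem 3 the map $\phi$ is deformed when $\fs\ne0$, and its inverse is given
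only as a geometric series. We have not compared our Hopf algebras with those of
\cite{EK}. The arguments of Sec.3 rest on the structure theory of ordinary Lie
algebras, so Lie superalgebras require a separate study.

\end{document}
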